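# Mutual Information Games and the Capacity of Jammed Channels with Feedback

Claude

*Autonomous unpublished manuscript*

## Abstract

We study communication with noiseless feedback against a jammer that knows the transmitted signal and has a limited budget. For the $q$-ary channel in which the jammer may change a fraction $\tau$ of the symbols, we determine the zero-error capacity for every $q\ge3$ and every $\tau$. It equals the Hamming bound throughout $\tau\le1/q$, a range in which it was known only at isolated points. We treat the receiver's current knowledge as a channel state, solve one sub-game per state, and link the sub-games by a price on the jammer's budget. We show that the max-min value of the mutual information game of correlated jamming bounds the feedback capacity of every discrete channel, and that it is attained at small budgets for all finite error costs. It is also attained at all budgets for the Z-channel, and at all powers for the AWGN channel, where the saddle point with linear jamming yields an optimal linear code.

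## 1 Introduction

Error correction with feedback, in which a jammer may alter a fraction $\tau$ of the symbols and the transmitter sees what was received, was introduced by Berlekamp [1]. For binary symbols, the capacity was found in [1] and [2]. It follows the Hamming bound for small $\tau$, and then a tangent line that reaches zero at $\tau=1/3$. For $q\ge3$ symbols, the rubber method of [3] gives the capacity for $\tau\ge1/q$, and meets the Hamming bound at a sequence of isolated points below $1/q$. The rates between these points were improved in [4], but to our knowledge the capacity there has remained open. For the Z-channel, [5] gives upper and lower bounds that do not meet. For the real channel with transmitter power $P$, jammer power $P_J$ and no noise, [6] obtains positive rates for $P_J/P$ up to $8/9$, and leaves the capacity open.

A jammer that knows the transmitted signal is called correlated in [7] and [8], where it plays a zero-sum game with mutual information as the payoff. Shafiee and Ulukus [8] bound the receiver's uncertainty by the error of a linear estimate, and obtain a saddle point consisting of Gaussian signalling and linear jamming. For fading channels, they split the game into one sub-game per channel state, link the sub-games through the multipliers of the power constraints, and compute the max-min strategy. They consider neither codes nor feedback of the channel output.

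In this paper, we construct and bound feedback codes, using their saddle point for the AWGN channel. Our main result is that, for $q\ge3$, the capacity of the $q$-ary channel is

$$
C(\tau)=\begin{cases}\log q-h(\tau)-\tau\log(q-1), & 0<\tau\le 1/q\\ (1-2\tau)\log(q-1), & 1/q\le\tau\le1/2\\ 0,&\tau\ge1/2\end{cases}\tag{1}
$$

where $h$ is the binary entropy function. The first line is the new part. The channel has no fading, but feedback creates a state, namely the plausibility of each message given the outputs so far. When no message stands out, the sub-game at that state is the mutual information game itself. The difficulty lies in the states where a few messages stand out, since a single message cannot be divided among the inputs. We handle all states with one potential function over pairs of messages, in which the prominent messages are weighted differently from the rest.

We then consider other channels. We show that the game value is the capacity at small budgets for all finite error costs. We prove a converse for the Z-channel that matches the lower bound of [5]. Finally, we show that the value of the single-user Gaussian game of [7], [8] is the feedback capacity, which settles the problem of [6].

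Several of our tools are standard. Exponential weights on messages go back to [1], [9], and splitting the weight among the inputs to [10]. We also use the small learning rate of multiplicative weights [11], an online gradient step for the price [12], and the recursion of Schalkwijk and Kailath [13]. Throughout, capacity means the largest rate of codes, and logarithms are natural.

## 2 System Model

A discrete channel consists of finite alphabets $\mathcal X$ and $\mathcal Y$ and a cost $d(x,y)\in[0,\infty]$, which the jammer pays to turn input $x$ into output $y$. Every input has at least one output of zero cost. We write $d_*$ for the largest finite cost.

A feedback code of length $n$ with $M$ messages sends $x_t=f_t(m,y_1,\dots,y_{t-1})$. Along an output sequence, message $m$ accumulates the cost

$$
D_m=\sum_t d\big(f_t(m,y_1,\dots,y_{t-1}),y_t\big)\tag{2}
$$

The jammer knows the code and the message, and may produce any output sequence with $D_m\le\tau n$, where $\tau>0$. The code is zero-error if, for every output sequence, at most one message has $D_m\le\tau n$. Let $M(n,\tau)$ be the largest size of such a code. The capacity is

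$$
C(\tau)=\limsup_{n\to\infty}\frac1n\log M(n,\tau)\tag{3}
$$

In every case that we solve, this is a limit. The $q$-ary channel has $\mathcal X=\mathcal Y$ of size $q$, with $d(x,x)=0$ and $d(x,y)=1$ otherwise. The Z-channel is binary, with $d(0,0)=d(1,1)=0$, $d(1,0)=1$ and $d(0,1)=\infty$.

The AWGN channel is

$$
Y_t=X_t+J_t+N_t\tag{4}
$$

where the $N_t$ are independent zero-mean Gaussian variables of variance $\sigma^2\ge0$. The input $X_t$ is a function of the message and the past outputs. The jamming signal $J_t$ may depend on the message, the inputs up to and including time $t$, the past outputs and private randomness. Every realization must satisfy

$$
\sum_{t=1}^nX_t^2\le nP,\qquad\sum_{t=1}^nJ_t^2\le nP_J\tag{5}
$$

where $P,P_J>0$. Here a rate is achievable if the error probability tends to zero uniformly over messages and jammers.

## 3 Jamming in Discrete Channels with Feedback

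In this section, we first obtain an upper and a lower bound for general costs, and then evaluate them for particular channels.

### 3.1 The Game Value as an Upper Bound

In the mutual information game, the transmitter chooses an input distribution $p$, and the jammer chooses a channel $W$ with expected cost at most $\tau$. The max-min value is

$$
V(\tau)=\max_p\ \min_{W:\,E[d]\le\tau}I(p,W)\tag{6}
$$

We show that, for every discrete channel,

$$
C(\tau)\le V(\tau)\tag{7}
$$

We first put a price $\lambda\ge0$ on the jammer's budget. With the convention $e^{-\lambda\cdot\infty}=0$, define

$$
\varphi_\lambda(p,y)=-\log\sum_xp(x)e^{-\lambda d(x,y)},\qquad g_0(\lambda)=\max_p\min_y\varphi_\lambda(p,y)\tag{8}
$$

Taking a zero-cost output of the most likely input shows that $0\le g_0(\lambda)\le\log|\mathcal X|$. The variational formula of rate-distortion theory [14] states that

$$
\min_W\{I(p,W)+\lambda E[d]\}=\inf_r\Big\{-\sum_xp(x)\log\sum_yr(y)e^{-\lambda d(x,y)}\Big\}\tag{9}
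$$

where $r$ ranges over the output distributions of full support. The expression in braces on the right is linear in $p$ and convex in $r$. By the minimax theorem, the maximum of (9) over $p$ is $-\log\max_r\min_x\sum_yr(y)e^{-\lambda d(x,y)}$. By the minimax theorem for the matrix $e^{-\lambda d}$, this equals $g_0(\lambda)$. Lagrange duality now gives

$$
V(\tau)=\sup_{\lambda\ge0}\{g_0(\lambda)-\lambda\tau\}\tag{10}
$$

In particular, $V$ is convex, and hence continuous for $\tau>0$.

To prove (7), fix a zero-error code, a budget $0<\tau'<\tau$, a block length $\ell$ and a step size $\mu>0$. The cost of one block takes at most $K=(\ell+1)^{|\mathcal X||\mathcal Y|}$ finite values. Put $\epsilon=(\log K)/\ell$ and $\Delta=\max\{d_*,\tau'\}$. We construct an output sequence block by block, keeping a set $S_k$ of messages and a price $\lambda_k$. Initially $S_1$ contains all messages and $\lambda_1=0$.

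During block $k$, give each message of $S_k$ the weight $e^{-\lambda_kj}$, where $j$ is its cost so far within the block. At each channel use, the normalized weights induce an input distribution $p$, and we choose an output with $\varphi_{\lambda_k}(p,y)\le g_0(\lambda_k)$. The total weight at the end of the block is then at least $|S_k|e^{-\ell g_0(\lambda_k)}$. Therefore, for some finite $j_k$, the set $S_{k+1}$ of messages in $S_k$ with block cost $j_k$ satisfies

$$
\log|S_{k+1}|\ge\log|S_k|+\lambda_kj_k-\ell g_0(\lambda_k)-\ell\epsilon\tag{11}
$$

Let $\xi_k=j_k/\ell-\tau'$ be the overspending, so that $|\xi_k|\le\Delta$, and update the price by

$$
\lambda_{k+1}=\max\{0,\lambda_k+\mu\xi_k\}\tag{12}
$$

We first bound the cost. Since $|S_{k+1}|\le|S_k|$, (11) gives $\lambda_kj_k/\ell\le\log|\mathcal X|+\epsilon$. Thus $\xi_k\le0$ whenever $\lambda_k\ge\Lambda=(\log|\mathcal X|+\epsilon)/\tau'$, and the price never exceeds $\Lambda+\mu\Delta$. By (12), every partial sum of the $\xi_k$ is at most $\Lambda/\mu+\Delta$. The surviving messages therefore have cost at most $\tau'n+\ell(\Lambda/\mu+\Delta)$, which is below $\tau n$ for large $n$.

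Next, we count the survivors. By (10) and (11), block $k$ lowers $\log|S_k|$ by at most $\ell(V(\tau')+\epsilon-\lambda_k\xi_k)$. From (12),

$$
\lambda_{k+1}^2\le\lambda_k^2+2\mu\lambda_k\xi_k+\mu^2\Delta^2\tag{13}
$$

so the average of $\lambda_k\xi_k$ over the blocks is at least $-\mu\Delta^2/2$. In each of the fewer than $\ell$ channel uses that remain, we keep the messages with the most common input and choose a zero-cost output for it. At most one message may survive, so

$$
\log M\le n\big(V(\tau')+\epsilon+\mu\Delta^2/2\big)+\ell\log|\mathcal X|\tag{14}
$$

Letting $n\to\infty$, and then $\ell\to\infty$, $\mu\to0$ and $\tau'\to\tau$, proves (7).

### 3.2 Sub-games and a Lower Bound

Here we assume that all costs are finite, and we fix $\lambda>0$. A *state* is a probability vector $\pi=(\pi_0,\pi_1,\dots,\pi_k)$, with $k\ge0$ arbitrary, such that $\pi_m\le1/2$ for every $m\ge1$. The indices $m\ge1$ stand for individual messages, and the index $0$ for a finely divisible pool of messages.

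In the sub-game at state $\pi$, the transmitter chooses an input $x_m$ for each individual message and a distribution $p$ for the pool. The jammer sees these choices and picks $y$. The value at the worst state is

$$
g(\lambda)=\inf_\pi\ \max_{x_1,\dots,x_k,\,p}\ \min_y\Big\{\pi_0\varphi_\lambda(p,y)+\lambda\sum_{m=1}^k\pi_md(x_m,y)\Big\}\tag{15}
$$

The state $\pi_0=1$ has value $g_0(\lambda)$, so $g\le g_0$. We show that

$$
\log M(n,\tau)\ge n\big(g(\lambda)-\lambda\tau\big)-O\big(\sqrt{n\log n}\big)\tag{16}
$$

Let $\eta,\delta\in(0,1/2]$, $B=1/(\eta\delta)$ and $M\ge2$. The code divides the messages into a *list* $L$ and a *pool*, and initially all of them are in the pool. The division depends only on past outputs, so both ends know it. Message $m$ has weight $w_m=e^{-\lambda D_m}$, where $D_m$ is its cost so far. Let $\Omega$ be the total weight of the pool, and define

$$
v_0=B\,\Omega^\eta,\qquad v_m=w_m^\eta\quad(m\in L)\tag{17}
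$$

The potential is

$$
\begin{aligned}\Phi&=\frac12v_0^2+v_0\sum_{m\in L}v_m+\sum_{\{m,m'\}\subset L}v_mv_{m'}\\&=\frac12\Big(v_0+\sum_{m\in L}v_m\Big)^2-\frac12\sum_{m\in L}v_m^2\end{aligned}\tag{18}
$$

where the pairs $\{m,m'\}$ consist of distinct messages. Note that $\Phi>0$. Each channel use has three steps.

First, as long as some message in the pool has $w_m>\delta\Omega$, we move it to the list and update $\Omega$. By concavity of the $\eta$-th power, such a move lowers $v_0$ by

$$
B\big(\Omega^\eta-(\Omega-w_m)^\eta\big)\ge B\eta\,\Omega^{\eta-1}w_m\ge\Omega^\eta\ge w_m^\eta\tag{19}
$$

Hence $v_0+\sum_Lv_m$ does not increase, while $\sum_Lv_m^2$ does. By the second line of (18), $\Phi$ does not increase. After these moves, every message in the pool has weight at most $\delta\Omega$.

Second, we choose the inputs. Expand the first line of (18) into its products, and draw one of them with probability proportional to its size. This gives a random pair of indices $(i,j)$, where the term $v_0^2/2$ gives $(0,0)$. Let $\pi_s$ be half the expected number of times that index $s$ occurs in the pair. A listed message occurs at most once, so $\pi$ is a state.

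Take $(x_m)$ and $p$ optimal for the sub-game at $\pi$, and assign $x_m$ to each listed message. If the pool is not empty, go through the inputs in order, and assign pool messages to input $x$ until their weight reaches $p(x)\Omega$ or the pool is exhausted. Every pool message is assigned, and the resulting weight fractions satisfy $p'(x)\le p(x)+\delta$. The transmitter sends the input assigned to the true message.

Third, the output $y$ arrives. Each $v_s$ is multiplied by $e^{-\eta c_s}$, where

$$
c_m=\lambda d(x_m,y)\quad(m\in L),\qquad c_0=\varphi_\lambda(p',y)\tag{20}
$$

If the pool is empty, then $\pi_0=0$ and $c_0$ plays no role. All the $c_s$ lie in $[0,\lambda d_*]$. The sum in (8) is at least $e^{-\lambda d_*}$, and replacing $p$ by $p'$ increases it by at most $|\mathcal X|\delta$. Thus $c_0\ge\varphi_\lambda(p,y)-|\mathcal X|e^{\lambda d_*}\delta$, and for every $y$,

$$
\sum_s\pi_sc_s\ge g(\lambda)-|\mathcal X|e^{\lambda d_*}\delta\tag{21}
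$$

Using $e^{-z}\le1-z+z^2/2$ for $z\ge0$, we find that $\Phi$ is multiplied by

$$
E\big[e^{-\eta(c_i+c_j)}\big]\le1-2\eta\sum_s\pi_sc_s+2\eta^2\lambda^2d_*^2\le e^{-2\eta(g(\lambda)-\epsilon)}\tag{22}
$$

where now $\epsilon=|\mathcal X|e^{\lambda d_*}\delta+\eta\lambda^2d_*^2$. After $n$ channel uses, whatever the outputs,

$$
\Phi\le\tfrac12B^2M^{2\eta}e^{-2\eta n(g(\lambda)-\epsilon)}\tag{23}
$$

Suppose that two messages end with cost at most $\tau n$, and put $\zeta=e^{-\eta\lambda\tau n}$. If such a message is listed, then its $v_m\ge\zeta$. If it is in the pool, then $v_0\ge B\zeta\ge2\zeta$. Wherever the two messages are, one term in the first line of (18) is at least $\zeta^2$. This contradicts (23) when

$$
\log M\le n\big(g(\lambda)-\lambda\tau-\epsilon\big)-\frac{\log B}{\eta}\tag{24}
$$

The code is therefore zero-error under (24). Taking $\delta=1/n$ and $\eta=\sqrt{(\log n)/n}$ proves (16).

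### 3.3 Jamming with $q$-ary Symbol Errors

We now prove (1). Write $\theta=e^{-\lambda}$. For the $q$-ary channel,

$$
\varphi_\lambda(p,y)=-\log\big(\theta+(1-\theta)p(y)\big),\qquad g_0(\lambda)=\log\frac{q}{1+(q-1)\theta}\tag{25}
$$

Let $b=1/2$ if $q\ge3$, and $b=1/3$ if $q=2$. We show that every sub-game has value at least $\gamma=\min\{g_0(\lambda),b\lambda\}$, that is,

$$
g(\lambda)\ge\min\{g_0(\lambda),b\lambda\}\tag{26}
$$

Fix a state $\pi$. Start with each individual message in a group of its own, and repeatedly merge two groups whose combined mass is at most $1/2$. At most three groups remain, since four groups would form two disjoint pairs, each of mass above $1/2$. If $q=2$ and three groups remain, merge the two lightest, whose combined mass is at most $2/3$. Give different inputs to different groups, and let $a_y$ be the mass assigned to symbol $y$. Then

$$
a_y\le1-b,\qquad\sum_ya_y=1-\pi_0\tag{27}
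$$

The payoff in (15) at output $y$ is $\pi_0\varphi_\lambda(p,y)+\lambda(1-\pi_0-a_y)$. If $\pi_0=0$, this is at least $b\lambda\ge\gamma$. If $\pi_0>0$, it is at least $\gamma$ exactly when $\theta+(1-\theta)p(y)\le H_y$, where

$$
H_y=\exp\frac{\lambda(1-\pi_0-a_y)-\gamma}{\pi_0}\tag{28}
$$

Since $\lambda(1-a_y)\ge b\lambda\ge\gamma$, we have $H_y\ge\theta$ for every $y$. Moreover $\lambda(1-1/q)\ge b\lambda\ge\gamma$, so Jensen's inequality and (27) give

$$
\frac1q\sum_yH_y\ge\exp\frac{(1-\pi_0)\lambda(1-1/q)-\gamma}{\pi_0}\ge e^{-\gamma}\ge\frac{1+(q-1)\theta}{q}\tag{29}
$$

The numbers $(H_y-\theta)/(1-\theta)$ are therefore nonnegative, and their sum is at least one. Dividing them by their sum gives a distribution $p$ that meets all the constraints. This proves (26).

Now let $q\ge3$. By (25), $g_0(\lambda)\le\lambda/2$ is equivalent to

$$
1+(q-1)\theta-q\sqrt\theta=(1-\sqrt\theta)\big(1-(q-1)\sqrt\theta\big)\ge0\tag{30}
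$$

Hence $g(\lambda)=g_0(\lambda)$ whenever $\theta\le(q-1)^{-2}$. The function $g_0$ is concave, and for $\tau<1-1/q$ the supremum in (10) is attained at $\theta=\tau/((1-\tau)(q-1))$, with

$$
V(\tau)=\log q-h(\tau)-\tau\log(q-1)\tag{31}
$$

This $\theta$ is at most $(q-1)^{-2}$ exactly when $\tau\le1/q$. In that range, (7) and (16) coincide, which proves the first line of (1).

The other two lines are due to [3], and we include the short argument. Taking $\theta=(q-1)^{-2}$ in (16) gives the rate $(1-2\tau)\log(q-1)$. For the converse, let $1/q<\tau<1/2$ and $t=\lfloor\tau n\rfloor$. The first $n-2j$ steps of a code that corrects $t$ errors must correct $t-j$ errors. Otherwise two messages survive these steps, and the jammer can follow each of them for $j$ further steps.

With $j=\lceil(qt-n)/(q-2)\rceil$, the shortened code has length $q(n-2t)/(q-2)+O(1)$, and its error fraction tends to $1/q$. Since $V$ is continuous and $V(1/q)=(1-2/q)\log(q-1)$, (7) gives the second line of (1). The third follows by monotonicity, and the proof of (1) is complete.

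For $q=2$, (16) and (26) give the Hamming bound up to $\tau=(3-\sqrt5)/4$, and then its tangent through $(1/3,0)$. This recovers the achievability results of [1], [2].

### 3.4 Jamming with a Small Budget

Now let $\mathcal X=\mathcal Y$ have size $q\ge2$, with $d(x,x)=0$ and arbitrary finite positive costs otherwise. Examples are the Lee metric and the squared difference. We show that

$$
C(\tau)=V(\tau)\quad\text{for all sufficiently small }\tau\tag{32}
$$

Scale the costs so that $d(x,y)\ge1$ for $x\ne y$. We first prove that $g(\lambda)=g_0(\lambda)$ for $\lambda\ge10\log q$. Let $p^*$ attain $g_0=g_0(\lambda)$, and put $\kappa=e^{-g_0}$ and $\theta=e^{-\lambda}$. Then $1/q\le\kappa\le1/q+\theta\le2/3$, so $g_0\le\lambda/10$. Also $p^*(y)\le\kappa\le2/3$ for every $y$.

Given a state, group the individual messages as in Section 3.3, so that $a_y\le2/3$. They contribute at least $\lambda(1-\pi_0-a_y)$ to the payoff. If $\pi_0\le1/5$, this is at least $2\lambda/15\ge g_0$, and any $p$ will do.

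Otherwise, put $u=(1-\pi_0)g_0/\pi_0\le4\log q$, and let $y^*$ maximize $a_y$. For $y\ne y^*$, the individual messages contribute at least $\lambda(1-\pi_0)/2\ge5\pi_0u$. Since $\pi_0(g_0+u)=g_0$, it suffices to find $p$ with

$$
\varphi_\lambda(p,y^*)\ge g_0+u,\qquad\varphi_\lambda(p,y)\ge g_0-4u\quad(y\ne y^*)\tag{33}
$$

Take

$$
p=(1-s)p^*+s\,p^*(\,\cdot\mid x\ne y^*),\qquad s=\frac{1-e^{-u}}{1-q\theta}\tag{34}
$$

Since $q\theta\le\min\{e^{-u},1/2\}$, we have $0\le s\le\min\{1,2u\}$. At $y^*$, the sum in (8) is at most $(1-s)\kappa+s\theta\le\kappa(1-s(1-q\theta))=\kappa e^{-u}$. At any other output, it is at most $(1+2s)\kappa\le\kappa e^{4u}$, because $p\le(1+2s)p^*$. This proves (33).

Finally, $g_0$ is nondecreasing and tends to $\log q$. It is strictly below $\log q$ at every finite $\lambda$, because the sums in (8), added over $y$, exceed one. For small $\tau$, the supremum in (10) may therefore be restricted to $\lambda\ge10\log q$. Then (7) and (16) give (32).

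### 3.5 Jamming with One-sided Errors

For the Z-channel, we show that

$$
C(\tau)=(1+\tau)\log\frac2{1+\tau}+\tau\log\tau,\qquad0<\tau<1\tag{35}
$$

With $\theta=e^{-\lambda}$, the sum in (8) is $p(1)$ at $y=1$, and $1-p(1)+\theta p(1)$ at $y=0$. These are equal at $p^*(1)=1/(2-\theta)$, so $g_0(\lambda)=\log(2-\theta)\le\lambda$. The supremum in (10) is attained at $\theta=2\tau/(1+\tau)$, and equals the right side of (35). The converse, which is the new part, is therefore (7).

Achievability is due to [5], and we give a short proof for completeness. Fix the maximizing $\lambda$, and call a message a candidate if its cost so far is finite. While there are more than $2^\ell$ candidates, spread them as evenly as possible over the words of length $\ell$ and weight $k=\lfloor\ell p^*(1)\rfloor$, and send the word of the true message. If the output block has weight $k-j$, every remaining candidate has paid exactly $j$.

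Under the product distribution $(p^*)^\ell$, the words of weight $k$ are equally likely and have total probability $e^{-o(\ell)}$. The expectation of $e^{-\lambda\cdot\text{cost}}$ is $e^{-\ell g_0}$ for every output block. Hence the fraction of these words that are compatible with the output is at most $e^{\lambda j-\ell g_0+o(\ell)}$. Uneven spreading costs at most a factor of two. Given $\epsilon>0$, we can thus fix $\ell$ so that each block multiplies the number of candidates by at most $e^{\lambda j-\ell(g_0-\epsilon)}$.

Let $\log M\le n(V(\tau)-2\epsilon)$. Suppose that a block ends at time $t$, and let $D\le\tau n$ be the common cost of the candidates. The true message is a candidate, so

$$
0\le n(g_0-\lambda\tau-2\epsilon)+\lambda D-t(g_0-\epsilon)\tag{36}
$$

Since $g_0\le\lambda$, this implies

$$
n-t\ge\tau n-D+\epsilon n/\lambda\tag{37}
$$

For large $n$ there is always time for another block, so this phase ends with at most $2^\ell$ candidates and with (37) in force.

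Now assign input $0$ to one candidate, for as long as it remains a candidate, and input $1$ to all the others. An output $1$ eliminates that candidate, and we choose another. An output $0$ costs each of the others one unit. After at most $\tau n-D+1+2^\ell$ channel uses, only one message is within the budget. By (37) there is enough time for this, which proves (35).

## 4 Jamming in AWGN Channels with Feedback

We now turn to (4), where no list is needed and the saddle point of the game gives the code directly. We show that the capacity is zero if $P_J\ge P$, and that for $P_J<P$,

$$
C=\begin{cases}\dfrac12\log\dfrac{P}{P_J+\sigma^2}, & P_J+\sigma^2\le\sqrt{PP_J}\\[2mm]\dfrac12\log\Big(1+\dfrac{(\sqrt P-\sqrt{P_J})^2}{\sigma^2}\Big), & P_J+\sigma^2>\sqrt{PP_J}\end{cases}\tag{38}
$$

This is the value of the single-user game in [7], [8]. For $\sigma=0$ it equals $\frac12\log(P/P_J)$, and our code then makes no errors.

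First, we prove the converse by linear jamming. If $P_J\ge P$, the jammer sends $J_t=-X_t$. Otherwise, it sends $J_t=-\rho X_t+G_t$, where the $G_t$ are independent zero-mean Gaussian variables of variance $\nu$, and $\rho^2P+\nu<P_J$. The martingale $\sum_tX_tG_t$ has variance at most $nP\nu$, so (5) holds with probability tending to one. The jammer falls silent if it is about to violate (5).

Outside an event of vanishing probability, the receiver therefore sees an AWGN channel with signal-to-noise ratio $(1-\rho)^2P/(\sigma^2+\nu)$. Feedback does not increase the capacity of that channel [15]. We let $(\rho,\nu)$ approach the saddle point of [8],

$$
\rho=\min\Big\{\sqrt{\frac{P_J}{P}},\ \frac{P_J+\sigma^2}{P}\Big\},\qquad\nu=P_J-\rho^2P\tag{39}
$$

and obtain the upper bound in (38).

Next, we construct the code. Let $P_J<P$, and for $\beta\in[0,1]$ define

$$
F(\beta)=\big((1-\beta)\sqrt P+\beta\sqrt{P_J}\big)^2+\beta^2\sigma^2\tag{40}
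$$

This bounds the mean squared error of the linear estimate $\beta Y$ of $X$, whatever the jammer does. Writing $A=\sqrt P-\sqrt{P_J}$, the minimizer on $[0,1]$ is $\beta=\min\{1,A\sqrt P/(A^2+\sigma^2)\}$. The minimum is $P_J+\sigma^2$ in the first case of (38), and $P\sigma^2/(A^2+\sigma^2)$ in the second. In both cases, the right side of (38) equals $\frac12\log(P/F(\beta))$.

Fix this $\beta$, and any $a>1$ with $a^2F(\beta)<P$. Map the messages to equally spaced points $X_1\in[-1,1]$, and send the amplified estimation error

$$
X_{t+1}=a(X_t-\beta Y_t)\tag{41}
$$

Let $T$ be the first $t\le n$ at which $\sum_{s\le t+1}X_s^2>nP$, with $T=\infty$ if there is none. After time $T$, the transmitter sends zeros instead, so (5) always holds for large $n$.

Put $U_s=(1-\beta)X_s-\beta J_s$ and $t=\min\{T,n\}$. Then $X_{s+1}=a(U_s-\beta N_s)$ for $s\le t$, and

$$
\sum_{s\le t+1}X_s^2\le1+a^2\Big(\sum_{s\le t}U_s^2-2\beta\sum_{s\le t}U_sN_s+\beta^2\sum_{s\le n}N_s^2\Big)\tag{42}
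$$

By the triangle inequality and (5), the first sum on the right is at most $n((1-\beta)\sqrt P+\beta\sqrt{P_J})^2\le nP$. Both $U_s$ and the event $\{s\le T\}$ are determined before $N_s$ is drawn. The second sum is therefore a stopped martingale, with mean zero and variance at most $nP\sigma^2$.

By Chebyshev's inequality, the right side of (42) is at most $a^2nF(\beta)+o(n)\le nP$ with probability tending to one, uniformly over messages and jammers. When $\sigma=0$, this holds always. On this event $T=\infty$, and iterating (41) gives

$$
\Big|X_1-\beta\sum_{t=1}^na^{1-t}Y_t\Big|=a^{-n}|X_{n+1}|\le a^{-n}\sqrt{nP}\tag{43}
$$

The receiver thus recovers $X_1$ whenever $M\le a^n/\sqrt{nP}$. Every rate below $\log a$ is achievable, and letting $a^2$ tend to $P/F(\beta)$ proves (38).

## 5 Summary and Conclusion

We determined the zero-error feedback capacity of the $q$-ary channel for all $q\ge3$ and all error fractions, by showing that the Hamming bound is attained throughout $\tau\le1/q$. The code plays one sub-game at each state of the receiver's knowledge. In this range of $\tau$, no state is worse for the transmitter than the one whose sub-game is the mutual information game.

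We also showed that the max-min value of that game is the feedback capacity of the Z-channel at all budgets, of the AWGN channel at all powers, and of channels with finite error costs at small budgets. For general costs and large budgets, our bounds (7) and (16) need not meet, and we have not determined the capacity there.
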